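# Dimension and volume growth under nonnegative Ricci curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under a lower Ricci bound, we prove that a typical ball of radius $\sqrt{rR}$ centred in $B_R(x)$ has volume at least a constant times the geometric mean of $\operatorname{vol}B_r(x)$ and $\operatorname{vol}B_R(x)$. We deduce that a $k$-dimensional asymptotic cone forces volume growth of order $k$, and that a $k$-dimensional Ricci limit space satisfies $\mathfrak m(B_r)\le Cr^k$ at every point. We then prove Milnor's finite generation conjecture and the Cheeger–Gromoll structure theorem for manifolds with $\mathrm{Ric}\ge0$ and volume growth $o(R^2)$. For linear volume growth we find the optimal diameter bound $\exp(o(\sqrt{\log R}))$ and show that every limit at infinity splits off a line. No noncollapsing is assumed.

## 1. Introduction

Manifolds are complete, connected and of dimension $n\ge2$. *Open* means noncompact, and a *cylinder* is a Riemannian product of $\mathbb R$ with a compact manifold. Write $V(x,r)=\operatorname{vol}B_r(x)$.

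A pointed Gromov–Hausdorff limit $X$ of $n$-manifolds with a uniform lower Ricci bound carries a renormalized limit measure $\mathfrak m$. By Colding–Naber [CN], there is an integer $k$ such that $\mathfrak m$-almost every point has tangent cone $\mathbb R^k$. We denote this *essential dimension* by $\dim X$. An *asymptotic cone* of $M$ is a limit of $(R_i^{-1}M,p)$ with $R_i\to\infty$.

### Previous results

Let $M$ be open with $\mathrm{Ric}\ge0$.

**Dimension and volume.** Calabi and Yau [Ya] proved $V(p,R)\ge cR$ for large $R$. At the other extreme, an $n$-dimensional asymptotic cone forces $V(p,R)\ge cR^n$ [CC2]. Ye [Ye, Problem 1.1] asked whether the volume growth order always bounds the dimension of some, or every, asymptotic cone. He proved this for some cone when $M$ is conic at infinity. On a $k$-dimensional limit space, $\mathfrak m(B_r(y))=O(r^k)$ was known for almost every $y$, without uniformity [CC2, CN]. The bound $O(r)$ was known at every point [KL].

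**Slow growth.** Sormani proved that if $M$ has linear volume growth, then it is a cylinder or $\operatorname{diam}\partial B_R(p)=o(R)$ [So2], and that $\pi_1(M)$ is finitely generated [So3]. In this setting Navarro–Pan–Zhu [NPZ1] proved that $\pi_1(M)$ is virtually abelian, and finite if $\mathrm{Ric}>0$. Huang–Huang [HH] proved the corresponding splitting of the universal cover.

The paper [NPZ1] asks whether finite generation, virtual abelianness and finiteness persist for growth $o(R^{1+\delta})$, $\delta<1$. The sequel [NPZ2] proves the last two assuming both sublinear diameter growth and stronger, *relative* volume bounds. It asks whether the diameter assumption is automatic, and its authors suspect that finiteness fails under an absolute volume bound.

**Limits at infinity.** Zhu [Zh] considered linear volume growth together with $\inf_xV(x,1)>0$. He proved that Busemann level sets then have bounded diameter and that every limit of $(M,y_i)$, $y_i\to\infty$, splits off a line. He asked whether the splitting holds without noncollapsing. In the collapsed case diameters can grow logarithmically [So1].

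### New results

**Theorem A (geometric mean inequality).** *If $\mathrm{Ric}\ge-1$ and $0<r\le R\le1$, then for every $x$,*
$$\frac1{V(x,R)}\int_{B_R(x)}\log^+\frac{V(x,r)\,V(x,R)}{V(y,\sqrt{rR})^2}\,dy\le C(n).$$
*If $\mathrm{Ric}\ge0$, this holds for all $0<r\le R$, by scaling.*

Theorem A bounds the volume of *every* small ball by the volumes of *typical* balls at an intermediate scale. This gives our main result.

**Theorem B (higher-dimensional Calabi–Yau theorem).** *Let $(M_i^n,x_i)\to(X,x)$ with $\mathrm{Ric}_{M_i}\ge-1$, and let $k=\dim X$. There is a constant $C$ such that, for all large $i$,*
$$V(y,r)\le Cr^k\,V(x_i,1)\qquad\text{for all }y\in B_{1/2}(x_i),\ 0<r\le1.\tag{1.1}$$
*Consequently:*

1. *For every compact $E\subset X$ there is $C_E$ with $\mathfrak m(B_r(y))\le C_Er^k$ for all $y\in E$ and $r\le1$. In particular, $\mathfrak m$ is locally bounded by a multiple of $\mathcal H^k$.*
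2. *If $\mathrm{Ric}_M\ge0$ and $(R_i^{-1}M,p)$ converges to an asymptotic cone of dimension $k$, then $\liminf_iV(p,R_i)/R_i^k>0$.*

Thus growth $O(R^\beta)$ forces every asymptotic cone to have dimension at most $\beta$. This solves Ye's problem for the essential dimension. We make no claim about the Hausdorff dimension.

**Theorem C (subquadratic growth).** *Let $M$ be open with $\mathrm{Ric}\ge0$ and $V(p,R)=o(R^2)$.*

1. *Either $M$ is a cylinder, or its only asymptotic cone is $([0,\infty),0)$, so that $\operatorname{diam}\partial B_R(p)=o(R)$.*
2. *The group $\pi_1(M)$ is finitely generated and virtually abelian. A finite cover of $M$ is isometric to $(\mathbb R^l\times N)/\mathbb Z^l$, where $N$ is simply connected and $\mathbb Z^l$ acts diagonally, as a lattice of translations on $\mathbb R^l$.*
3. *If $\mathrm{Ric}>0$ at one point, then $\pi_1(M)$ is finite.*

This answers the questions quoted from [NPZ1, NPZ2], and shows that the suspected counterexample does not exist. The hypothesis cannot be weakened to $O(R^2)$. Part 1 fails for $\mathbb R^2$. The splitting in part 2, and part 3, fail for Nabonnand's metrics on $\mathbb R^3\times S^1$ with $\mathrm{Ric}>0$ and quadratic growth (see [NPZ1, §1]).

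**Theorem D (linear growth).** *Let $M$ be open with $\mathrm{Ric}\ge0$ and $V(p,R)=O(R)$.*

1. *Either $M$ is a cylinder, or $\operatorname{diam}\partial B_R(p)\le\exp\big(o(\sqrt{\log R})\big)$.*
2. *For every sequence $y_i\to\infty$, every pointed Gromov–Hausdorff limit of $(M,y_i)$ splits off a line.*

*The rate in part 1 is optimal. For every function $\varepsilon(R)\to0$, there is such a metric on $\mathbb R^3\times S^2$ with $\operatorname{diam}\partial B_R(p)\ge\exp(\varepsilon(R)\sqrt{\log R})$ along a sequence $R\to\infty$.*

Part 2 answers Zhu's question. All diameters are measured with the distance of $M$.

### Method

If the Jacobi fields along a ray grow like $t^{p_j}$, then $\mathrm{Ric}\ge0$ suggests $\sum p_j^2\le\sum p_j$. So each direction visible in an asymptotic cone should cost a full power of volume, even if other directions shrink. Cut points and collapse obstruct a direct proof along these lines. We instead apply the Bakry–Émery inequality to a combination of two logarithmic heat kernels, at the length scales $R$ and $\sqrt{rR}$.

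The variational form of the Bakry–Émery inequality used below appears in [GM, KZ]. Heat kernel methods were recently used for *upper* bounds on volume growth in [Ge, KZ].

## 2. An entropy inequality at two scales

In §§2–4 we assume $\mathrm{Ric}\ge-K$ with $0\le K\le1$. Heat-flow times lie in $(0,10]$, and $C$ depends only on $n$ unless stated otherwise. Let $p_t(x,y)$ be the kernel of $P_t=e^{t\Delta}$. It has total mass one. Call a function *admissible* if it is locally Lipschitz and its gradient grows at most polynomially.

We use the following standard estimates, in which $d=d(x,y)$. The Li–Yau bounds [LY] and their analogue for the time derivative [Gri] are
$$\frac{e^{-Cd^2/t}}{CV(x,\sqrt t)}\le p_t(x,y),\qquad p_t(x,y)+t|\partial_tp_t(x,y)|\le\frac{Ce^{-d^2/(Ct)}}{V(x,\sqrt t)}.\tag{2.1}$$
Together with the Hamilton–Kotschwar estimate [Ko], they give
$$t|\nabla\log p_t|^2\le C(1+d^2/t).\tag{2.2}$$
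For admissible $h$, the Bakry–Émery and local Poincaré inequalities [BGL] are
$$|\nabla P_sh|^2\le e^{2Ks}P_s|\nabla h|^2,\qquad P_sh^2-(P_sh)^2\le Cs\,P_s|\nabla h|^2.\tag{2.3}$$
By volume comparison, (2.1) gives $\int d^jp_t\le C_jt^{j/2}$. The bounds (2.1) and (2.2) also justify all differentiations under the integral sign and integrations by parts below.

Define the entropy and the Fisher information by
$$S(y,s)=-\int p_s(y,z)\log p_s(y,z)\,dz,$$
$$I(y,s)=\partial_sS(y,s)=\int|\nabla_z\log p_s(y,z)|^2\,p_s(y,z)\,dz.$$
Then $S$ is $C^1$, and
$$|S(y,s)-\log V(y,\sqrt s)|\le C,\qquad0\le I\le C/s,\qquad|\nabla S|\le C/\sqrt s.\tag{2.4}$$
These bounds follow from (2.1) and (2.2). For the last one, write $\nabla S=-\int\nabla_yp_s\,\big(\log p_s+\log V(y,\sqrt s)\big)\,dz$.

**Lemma 2.1.** *Let $f$ be admissible, $v\in T_yM$ and $\lambda\in\mathbb R$. At $(y,s)$,*
$$2\lambda\big(\partial_sP_sf-\langle v,\nabla S\rangle\big)\le\lambda^2I+e^{2Ks}|v|^2-2\langle v,\nabla P_sf\rangle+P_s|\nabla f|^2.$$

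*Proof.* Fix $y$ and $s$, and put $\ell=\log p_s(y,\cdot)$. At the point $y$ we have
$$\nabla P_s\ell=-\nabla S,\qquad P_s|\nabla\ell|^2=I,\qquad P_s\langle\nabla f,\nabla\ell\rangle=\int\langle\nabla f,\nabla p_s(y,\cdot)\rangle=-\partial_sP_sf.$$
By (2.3), $2\langle v,\nabla P_sh\rangle\le e^{2Ks}|v|^2+P_s|\nabla h|^2$. Take $h=f+\lambda\ell$ and expand. ∎

**Proposition 2.2.** *Let $0<r\le R\le1$ and $\varphi=\log V(\cdot,\sqrt{rR})$. Then*
$$P_{R^2}\varphi(x)\ge\tfrac12\log V(x,r)+\tfrac12\log V(x,R)-C.$$

*Proof.* Put $J(t)=I(x,t)$ and
$$F(t,s)=\int S(y,s)\,p_t(x,y)\,dy.$$
Fix $t$ and $s$. Apply Lemma 2.1 at each $y$, with the fixed function $f=-\log p_{t+s}(x,\cdot)$ and with $v=-\nabla_y\log p_t(x,y)$. Then integrate against $p_t=p_t(x,y)\,dy$. Integration by parts and the semigroup law give
$$\int\langle v,\nabla S\rangle p_t=\partial_tF,\qquad\int I\,p_t=\partial_sF,\qquad\int|v|^2p_t=J(t),$$
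$$\int\langle v,\nabla P_sf\rangle p_t=\int(\Delta P_sf)\,p_t=\int f\,\Delta p_{t+s}=J(t+s),$$
$$\int(P_s|\nabla f|^2)\,p_t=J(t+s).$$
Hence, for every $\lambda>0$,
$$\partial_tF+\frac\lambda2\,\partial_sF\ \ge\ J(t+s)-\frac{e^{2Ks}J(t)-J(t+s)}{2\lambda}.\tag{2.5}$$

We integrate (2.5) along the curve
$$t=\tau^2,\qquad s=2r\tau+r^2,\qquad r\le\tau\le R,$$
taking $\lambda=2r/\tau$. On this curve $t+s=(\tau+r)^2$ and $dF/d\tau=2\tau(\partial_tF+\frac\lambda2\partial_sF)$. So
$$\frac{dF}{d\tau}\ge\frac{(\tau^2+4r\tau)\,J((\tau+r)^2)-e^{2Ks}\tau^2J(\tau^2)}{2r}.$$
Let $D(\tau)=\tau^2J(\tau^2)$, so that $0\le D\le C$. Since $\tau^2+4r\tau=(\tau+r)^2+2r(\tau+r)-3r^2$, the right side equals
$$\frac{D(\tau+r)}{\tau+r}+\frac{D(\tau+r)-D(\tau)}{2r}-\frac{3r\,D(\tau+r)}{2(\tau+r)^2}-\frac{e^{2Ks}-1}{2r}\,D(\tau).$$

The first term is $\frac12\frac d{d\tau}S(x,(\tau+r)^2)$. The other three have bounded integrals over $[r,R]$. Indeed, the second integrates to $\frac1{2r}\big(\int_R^{R+r}D-\int_r^{2r}D\big)$, the third is $O(r/\tau^2)$, and the fourth is bounded because $s\le3r$. Therefore
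$$F(R^2,2rR+r^2)-F(r^2,3r^2)\ge\tfrac12\big(S(x,(R+r)^2)-S(x,4r^2)\big)-C.$$

By (2.4) and volume doubling, $F(R^2,2rR+r^2)\le P_{R^2}\varphi(x)+C$, and the right side is at least $\frac12\log\big(V(x,R)/V(x,r)\big)-C$. The gradient bound in (2.4) gives
$$F(r^2,3r^2)\ge S(x,3r^2)-C\ge\log V(x,r)-C.$$
Combining these inequalities proves the proposition. ∎

## 3. Proof of Theorem A

It remains to show that $\log V(\cdot,\rho)$ has bounded mean oscillation, uniformly in $\rho$.

Let $\gamma$ be a unit-speed geodesic, let $f$ be $1$-Lipschitz, and put $w(t)=P_sf(\gamma(t))-t$. Take $v=\dot\gamma(t)$ in Lemma 2.1 and optimize over $\lambda$. This gives $e^{2Ks}-1-2w'\ge0$ and
$$\Big|(\partial_sP_sf)(\gamma(t))-\frac d{dt}S(\gamma(t),s)\Big|^2\le\frac Cs\,\big(e^{2Ks}-1-2w'(t)\big).\tag{3.1}$$

The next lemma is due to Colding–Naber [CN]. We give a short proof from (3.1). The bound on $w$ in it is close to [KZ, Proposition 2.2].

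**Lemma 3.1.** *Let $\gamma:[0,3a]\to M$ be a unit-speed minimizing geodesic, with $a\le2$. For $\rho\le1$ and $t_1,t_2\in[a,2a]$,*
$$|\log V(\gamma(t_1),\rho)-\log V(\gamma(t_2),\rho)|\le C.$$

*Proof.* Let $s=\rho^2$. Put $\psi(d)=d$ for $d\ge a$ and $\psi(d)=(d^2+a^2)/(2a)$ for $d\le a$. Let $f=\psi(d(\gamma(0),\cdot))$ and $\bar f=\psi(d(\gamma(3a),\cdot))$. These functions are $1$-Lipschitz, and $f+\bar f\ge3a$. By Laplacian comparison, $\partial_sP_sf\le C/a$ and $\partial_sP_s\bar f\le C/a$.

For $t\in[a,2a]$ it follows that $P_sf(\gamma(t))\le t+Cs/a$ and $P_s\bar f(\gamma(t))\le3a-t+Cs/a$. Hence $|w|\le Cs/a$ on $[a,2a]$.

So the right side of (3.1) has integral at most $C/a$ over $[a,2a]$. By Cauchy–Schwarz and the bound $\partial_sP_sf\le C/a$, we get $S(\gamma(t_2),s)-S(\gamma(t_1),s)\le C$ for $t_1\le t_2$. Reversing $\gamma$ gives the opposite bound. Now use (2.4). ∎

Write $\varphi_B$ for the mean of $\varphi$ over $B$.

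**Lemma 3.2.** *Let $\rho\le1$ and $\varphi=\log V(\cdot,\rho)$. Every ball $B$ of radius at most $2$ satisfies*
$$\int_B|\varphi-\varphi_B|\le C\operatorname{vol}B.$$
*Moreover, $|P_{R^2}\varphi(x)-\varphi_{B_R(x)}|\le C$ for $R\le1$.*

*Proof.* Almost every pair $y,z\in B$ is joined by a unique minimizing geodesic. Let $L$ be its length and $m$ its midpoint. Let $\delta=\delta(y,z)\in[0,\frac12]$ be the largest number such that the geodesic from $z$ to $y$ remains minimizing when prolonged by $\delta L$ beyond $y$.

Parametrize the prolonged geodesic from its new endpoint. Then $y$ and $m$ have parameters $\delta L$ and $(\delta+\frac12)L$, and the latter is at most two thirds of the total length. Applying Lemma 3.1 on dyadic intervals gives $|\varphi(y)-\varphi(m)|\le C\log(1/\delta)$. By symmetry,
$$|\varphi(y)-\varphi(z)|\le C\log\frac1{\delta(y,z)}+C\log\frac1{\delta(z,y)}.\tag{3.2}$$

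Fix $z\in B$ and $0<\epsilon\le\frac12$. Let $B'\supset B$ be the ball about $z$ of twice the radius of $B$. Radial contraction toward $z$ by the factor $1/(1+\epsilon)$ maps $B'\setminus\mathrm{Cut}(z)$ injectively into $\{y\in B':\delta(y,z)\ge\epsilon\}$. By Bishop's comparison its Jacobian is at least $1-C\epsilon$. Thus
$$\operatorname{vol}\{y\in B:\delta(y,z)<\epsilon\}\le C\epsilon\operatorname{vol}B'\le C\epsilon\operatorname{vol}B.$$
Integrating (3.2) over $B\times B$ proves the first claim.

By the first claim and doubling, the means of $\varphi$ over two $R$-balls with centres at distance at most $R$ differ by at most $C$. By chaining, the mean of $|\varphi-\varphi_{B_R(x)}|$ over any ball $B_R(z)$ is at most $C(1+d(x,z)/R)$. Summing over a maximal $R$-separated set of centres and using (2.1) proves the second claim. ∎

*Proof of Theorem A.* Take $\rho=\sqrt{rR}$. Proposition 2.2 and Lemma 3.2 give
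$$\log\big(V(x,r)V(x,R)\big)\le2\varphi_{B_R(x)}+C.$$
So the integrand in Theorem A is at most $C+2|\varphi(y)-\varphi_{B_R(x)}|$. Its mean is bounded by Lemma 3.2. ∎

## 4. Proof of Theorem B

For $u:M\to\mathbb R^k$, let $G=(\langle\nabla u_a,\nabla u_b\rangle)_{a,b}$ be its Gram matrix.

**Lemma 4.1.** *Let $u:M\to\mathbb R^k$ be smooth and compactly supported, with $|\nabla u|+|\Delta u|\le\Lambda$. Suppose that $G(y)\ge\frac12\mathrm{Id}$ and that $P_s|\nabla^2u|^2(y)\le\Lambda$ for all $s\le1$. Then*
$$V(y,\rho)\le C(n,\Lambda)\,\rho^k\,V(y,1)\qquad(0<\rho\le1).$$

*Proof.* Here constants may depend on $\Lambda$, and every $P_s$ is evaluated at $y$. After an affine change of $u$, assume $u(y)=0$ and $G(y)=\mathrm{Id}$. Then $P_s|u|^j\le C_js^{j/2}$ and $P_s|\nabla G|^2\le C$.

Integration by parts and Cauchy–Schwarz give $|\partial_sP_sG|\le(I\,P_s|\nabla G|^2)^{1/2}\le Cs^{-1/2}$. Hence $|P_sG-\mathrm{Id}|\le C\sqrt s$, and the Poincaré inequality in (2.3) yields
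$$P_s|G-\mathrm{Id}|^2\le Cs.$$

Let $Z=\frac12\nabla|u|^2=\sum_au_a\nabla u_a$. Since $\operatorname{div}Z=\operatorname{tr}G+u\cdot\Delta u$, we have $P_s(\operatorname{div}Z)=k+O(\sqrt s)$. Integrating in $s$ gives $P_s|u|^2=2ks+O(s^{3/2})$. Therefore
$$P_s|Z|^2\le P_s|u|^2+P_s\big(|G-\mathrm{Id}|\,|u|^2\big)\le2ks+Cs^{3/2}.$$

On the other hand,
$$\big(P_s(\operatorname{div}Z)\big)^2=\Big(\int\langle Z,\nabla p_s(y,\cdot)\rangle\Big)^2\le I(y,s)\,P_s|Z|^2.$$
So $I(y,s)\ge\frac k{2s}-Cs^{-1/2}$. Integrate over $[\rho^2,1]$ and use (2.4). ∎

We use two results of Cheeger–Colding [CC1, CC2].

* *Cutoffs.* For $\sigma\le1$, or for every $\sigma$ if $\mathrm{Ric}\ge0$, there is a smooth $\phi:M\to[0,1]$ supported in $B_{2\sigma}(z)$ and equal to $1$ on $B_\sigma(z)$, with $\sigma|\nabla\phi|+\sigma^2|\Delta\phi|\le C(n)$.
* *Splitting maps.* Suppose $z_i\to z\in X$, where $z$ has tangent cone $\mathbb R^k$, and let $\epsilon>0$. There are arbitrarily small $\sigma$ such that, for large $i$, some harmonic map $B_{2\sigma}(z_i)\to\mathbb R^k$ has gradient at most $C(n)$, and the mean of $|G-\mathrm{Id}|$ over $B_\sigma(z_i)$ is at most $\epsilon$.

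*Proof of Theorem B.* We may assume $k\ge1$. Choose $z\in B_{1/4}(x)$ with tangent cone $\mathbb R^k$, and points $z_i\to z$. Choose $\sigma<\frac18$ and splitting maps that vanish at $z_i$ and satisfy $G\ge\frac12\mathrm{Id}$ on at least half of the volume of $B_\sigma(z_i)$. From now on constants may depend on $\sigma$, but not on $i$.

Multiplying by cutoffs gives compactly supported maps $u_i$ with $|\nabla u_i|+|\Delta u_i|\le C$. By Bochner's formula,
$$\int|\nabla^2u_i|^2\le\int\big(|\Delta u_i|^2+|\nabla u_i|^2\big)\le CV(z_i,\sigma).$$
For $h\ge0$ and $s\le1$, the Li–Yau Harnack inequality gives $P_sh\le\frac Cs\int_0^{2s}P_th\,dt$. The Hopf–Dunford–Schwartz maximal inequality then gives
$$\operatorname{vol}\Big\{\sup_{s\le1}P_s|\nabla^2u_i|^2>\Lambda\Big\}\le\frac C\Lambda\,V(z_i,\sigma).$$
Fix $\Lambda$ large. By Lemma 4.1 and doubling, there are sets $E_i\subset B_{1/2}(x_i)$ with $\operatorname{vol}E_i\ge C^{-1}V(x_i,1)$ such that
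$$V(y',\rho)\le C\rho^kV(x_i,1)\qquad(y'\in E_i,\ \rho\le1).$$

Now let $y\in B_{1/2}(x_i)$ and $r\le1$ be arbitrary. The set $E_i$ fills a definite fraction of $B_1(y)$. So Theorem A, centred at $y$ with $R=1$, provides a point $y'\in E_i$ with
$$V(y,r)\,V(y,1)\le C\,V(y',\sqrt r)^2\le Cr^k\,V(x_i,1)^2.$$
Since $V(y,1)\ge C^{-1}V(x_i,1)$, this proves (1.1).

Part 1 follows by passing to the limit and varying the base point. Part 2 is (1.1) for $M_i=R_i^{-1}M$, $y=p$ and $r=1/R_i$. ∎

A Ricci limit space with $\dim X\le1$ is a point, an interval, a half-line, a line or a circle [KL]. This gives a uniform version of the case $k=2$.

**Corollary 4.2.** *Suppose $\mathrm{Ric}\ge0$, and that three points at distance $h$ from $q$ have mutual distances at least $h$. Then $V(q,h)\ge c(n)(h/r)^2\,V(q,r)$ for all $r\le h$.*

*Proof.* Otherwise, take a sequence of counterexamples with constants tending to $0$. Rescale so that $h=1$ and pass to a limit $X$. It has three distinct points at distance $1$ from the base point, so $\dim X\ge2$. This contradicts (1.1). ∎

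## 5. Subquadratic growth

### Proof of Theorem C, part 1

By Theorem B, every asymptotic cone has dimension at most one. Being noncompact, it is $X_a=([-a,\infty),0)$ for some $a\in[0,\infty]$, where $X_\infty=(\mathbb R,0)$. Choose $a(R)$ so that $X_{a(R)}$ is a closest such space to $(R^{-1}M,p)$. If $R_i\to\infty$, $a(R_i)\to a$ and $\lambda_i\to\lambda\in(0,\infty)$, then $a(\lambda_iR_i)\to a/\lambda$.

Fix $A\in(0,\infty)$. It follows that, for all large $R$, the bound $a(R)\le A$ implies $a\le A$ on $[2R,4R]$, and hence on $[2R,\infty)$. If some cone has finite $a$, then rescaling it shows $\liminf a(R)=0$. Therefore $a(R)\to0$, and the only cone is $([0,\infty),0)$.

Otherwise every cone is a line. Take a ray $\gamma$ from $p$, and write $|y|=d(p,y)$. As $y\to\infty$, the continuous function $\theta(y)=d(y,\gamma(|y|))/|y|$ has exactly the limit values $0$ and $2$. So $\{\theta=1\}$ is bounded, and it separates the unbounded sets $\{\theta<1\}$ and $\{\theta>1\}$. Segments joining divergent sequences in these two sets subconverge to a line. By the splitting theorem [CG], $M=\mathbb R\times N$. If $N$ were noncompact, the Calabi–Yau bound on $N$ would give $V(p,R)\ge cR^2$. So $M$ is a cylinder. ∎

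### A Bochner theorem

Anderson [An] used minimal hypersurfaces to control $b_1$ under volume growth conditions. We use approximate multivalued minimal graphs, whose flux is essentially bounded however fast the cohomology class grows.

**Proposition 5.1.** *If $\mathrm{Ric}\ge0$ and $\liminf_{R\to\infty}V(p,R)/R^2=0$, then every class in $H^1(M;\mathbb R)$ contains a parallel $1$-form.*

*Proof.* For compact $M$ this is Bochner's theorem, so assume $M$ is open. We use the following standard fact.

$(*)$ If smooth tensor fields $T_j$ tend to $0$ in $W^{1,2}_{\rm loc}$, then every smooth loop has arbitrarily $C^1$-small perturbations on which a subsequence of $T_j$ tends to $0$ uniformly.

To see this, move the loop by the flows of finitely many vector fields that span $TM$ along it. Then apply Fubini's theorem and the embedding $W^{1,2}(S^1)\subset C^0(S^1)$.

Let $\alpha$ be a smooth closed $1$-form that is not exact. Scale it so that $\int_c\alpha=4\operatorname{length}(c)>0$ for some smooth loop $c$. Choose $R_j\to\infty$ with $V(p,2R_j)/R_j^2\to0$, and let $\phi_j$ be the cutoffs of §4 at scale $R_j$ about $p$. Bochner's formula gives $\|\nabla^2\phi_j\|_2\le\|\Delta\phi_j\|_2$. Hence
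$$\int|\nabla^2\phi_j|\le C\,V(p,2R_j)/R_j^2\to0.\tag{5.1}$$

*Step 1: a variational problem.* Take a smooth bounded domain $\Omega_j\supset\overline{B}_{2R_j}(p)$. For $\epsilon_j\in(0,1]$, put
$$\Phi_j(\xi)=\sqrt{1+|\xi|^2}+\tfrac12\epsilon_j|\xi|^2.$$
For $\lambda\in[0,1]$, let $\omega=\omega_{j,\lambda}$ minimize $\int_{\Omega_j}\Phi_j(\omega)$ among the forms $\lambda\alpha+du$ with $u\in W^{1,2}(\Omega_j)$.

We have $\epsilon_j\le D^2\Phi_j\le2$. So the minimizing form exists, is unique, and depends continuously on $\lambda$ in $L^2$. It is smooth in the interior by the De Giorgi–Nash and Schauder theories. Comparison with $u=0$ bounds $\epsilon_j\int_{\Omega_j}|\omega|^2$ independently of $\epsilon_j$ and $\lambda$. We can therefore fix $\epsilon_j$ so small that
$$\int|\nabla^2\phi_j|\,\epsilon_j^2|\omega|^2\le1/j\qquad\text{for all }\lambda\in[0,1].\tag{5.2}$$

*Step 2: an integral estimate.* Put $W=\sqrt{1+|\omega|^2}$ and $Y=(W^{-1}+\epsilon_j)\,\omega^\sharp$. Then $\operatorname{div}Y=0$ and $|Y|\le1+\epsilon_j|\omega|$. The Bochner–Yano identity reads
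$$\operatorname{div}(\nabla_YY)=\operatorname{tr}(\nabla Y\circ\nabla Y)+\mathrm{Ric}(Y,Y).$$
Here $\nabla Y=BH$, where $H=\nabla\omega$ is symmetric and $B=D^2\Phi_j(\omega)\ge W^{-3}\mathrm{Id}$. Diagonalizing $B$ shows that $\operatorname{tr}(BHBH)\ge W^{-6}|H|^2$. Multiply the identity by $\phi_j$ and integrate by parts twice. By (5.1) and (5.2),
$$\int\phi_j\,W^{-6}|\nabla\omega|^2\le\int\nabla^2\phi_j(Y,Y)\to0,$$
uniformly in $\lambda$.

The bounded quantities $q=W^{-2}$ and $\eta=W^{-3}\omega$ satisfy $|\nabla q|+|\nabla\eta|\le6W^{-3}|\nabla\omega|$. So, for any choice of $\lambda_j$, a subsequence of $(q,\eta)$ converges in $W^{1,2}_{\rm loc}(M)$ to a constant $q_\infty$ and a parallel form $\eta_\infty$.

*Step 3: choice of $\lambda_j$.* First take $\lambda_j=1$. Every loop $C^1$-close to $c$ contains a point where $|\omega|\ge2$, that is, $q\le\frac15$. By $(*)$, every subsequential limit has $q_\infty\le\frac15$. So, for large $j$, the mean of $q$ over $B_1(p)$ is less than $\frac12$ at $\lambda=1$. At $\lambda=0$ it equals $1$. Choose $\lambda_j$ so that this mean equals $\frac12$.

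Along a subsequence, $\lambda_j\to\lambda$ and $q_\infty=\frac12$. The forms $\omega_{j,\lambda_j}=q^{-3/2}\eta$ then subconverge almost everywhere to a parallel form $\omega_\infty$ of unit length. Applying $(*)$ to $(q-q_\infty,\eta-\eta_\infty)$ near any given loop shows that $\omega_\infty$ and $\lambda\alpha$ have the same integral over that loop. Thus $[\omega_\infty]=\lambda[\alpha]$.

If $\lambda\ne0$, we are done. If $\lambda=0$, then $\omega_\infty$ is exact, parallel and nonzero, so $M=\mathbb R\times N$. As before, $N$ is compact, and Bochner's theorem on $N$ finishes the proof. ∎

### Proof of Theorem C, parts 2 and 3

By part 1, $M$ is a cylinder or has sublinear diameter growth. Hence $\pi_1(M)$ is finitely generated [So3], and so it is virtually nilpotent [Mi, Gro]. Finite covers also have growth $o(R^2)$. After passing to one, we may assume that $\Gamma=\pi_1(M)$ is torsion-free and nilpotent.

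Let $\Gamma\to\mathbb Z^l$ be its maximal free abelian quotient, with kernel $\Gamma'$. By Proposition 5.1, the components of this homomorphism are the periods of $l$ parallel forms. They are independent in cohomology, and hence at every point. Therefore $\widetilde M=\mathbb R^l\times N$. The group $\Gamma$ acts diagonally, and it acts on $\mathbb R^l$ through a lattice of translations, with kernel $\Gamma'$. It remains to show that $\Gamma'$ is trivial.

Put $N'=N/\Gamma'$, so that $M=(\mathbb R^l\times N')/\mathbb Z^l$. The product of a small ball in $\mathbb R^l$ with $N'$ injects into $M$. So $N'$ has volume growth $o(R^2)$, and Proposition 5.1 applies to it. (The proposition is trivial in dimensions $0$ and $1$.)

Suppose $\Gamma'\ne1$. This group is finitely generated, torsion-free and nilpotent, so $H^1(N';\mathbb R)=\operatorname{Hom}(\Gamma',\mathbb R)\ne0$. Since $\Gamma$ is nilpotent, it acts unipotently on this space by conjugation. Hence it fixes a nonzero class.

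The parallel forms in that class form a nonempty finite-dimensional affine space. Its unique element of least norm is $\mathbb Z^l$-invariant, so it descends to a closed form on $M$. The periods of this form give a homomorphism $\Gamma\to\mathbb R$ that does not vanish on $\Gamma'$. This contradicts the definition of $\Gamma'$, and part 2 follows.

If $\mathrm{Ric}>0$ somewhere, then $l=0$. This gives part 3. ∎

## 6. Linear growth

Theorem D is clear for cylinders. By Theorem C we may therefore assume that the only asymptotic cone of $M$ is $([0,\infty),0)$. In this section constants may depend on $M$.

**Lemma 6.1.** *There is a ray $\sigma$ with $d(p,\sigma(0))\le1$ and $V(\sigma(t),1)\ge\exp\big(-o(\sqrt{\log t})\big)$.*

*Proof.* Let $\gamma$ be a ray from $p$, and let $b=\lim_{T\to\infty}\big(T-d(\cdot,\gamma(T))\big)$ be its Busemann function. Then $b$ is $1$-Lipschitz and $\mu=\Delta b$ is a nonnegative measure. Testing with a Lipschitz cutoff gives $\mu(B_R(p))\le V(p,2R)/R$, so $\mu$ is finite. Consequently $\partial_sP_sb=P_s\mu\ge0$, and the continuous function $U=P_1b-b$ satisfies
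$$U\ge0,\qquad\int_MU=\mu(M)<\infty.$$

For $T\ge4$ and almost every $y\in B_1(p)$, let $\sigma_y^T$ be the unit-speed segment from $y$ to $\gamma(T)$. For $t\le T/2$, the map $y\mapsto\sigma_y^T(t)$ is injective off the cut locus of $\gamma(T)$, and its Jacobian is at least $3^{1-n}$. Its image lies in $\{|d(\cdot,\gamma(T))-(T-t)|\le1\}$. Hence
$$\int_{B_1(p)}\int_0^{T/2}U(\sigma_y^T(t))\,dt\,dy\le2\cdot3^{n-1}\int_MU.$$
For each $T$, choose $y$ for which the inner integral is at most its mean. A subsequence of these segments converges to a ray $\sigma$ with
$$b(\sigma(t))=b(\sigma(0))+t,\qquad\int_0^\infty U(\sigma(t))\,dt<\infty.$$

Apply (3.1) along $\sigma$ with $K=0$, $s=1$ and $f=b-b(\sigma(0))$. Then $w=U\circ\sigma$. We obtain $w'\le0$ and
$$\frac d{dt}S(\sigma(t),1)\ge-C\sqrt{|w'(t)|}.$$
Also $\int_0^\infty t|w'|\,dt\le\int_0^\infty w\,dt<\infty$. By Cauchy–Schwarz, for $t>t_0>0$,
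$$S(\sigma(t),1)\ge S(\sigma(t_0),1)-C\Big(\int_{t_0}^\infty\tau|w'(\tau)|\,d\tau\Big)^{1/2}\sqrt{\log(t/t_0)}.$$
The integral tends to $0$ as $t_0\to\infty$. Now use (2.4). ∎

### Proof of Theorem D, parts 1 and 2

Let $R=d(p,y)$ be large. Let $\sigma(t)$ be a point of $\sigma$ nearest to $y$, and put $h=d(y,\sigma(t))$. Since the asymptotic cone is $([0,\infty),0)$, we have $h=o(R)$ and $t/R\to1$, uniformly in $y$.

Suppose $h\ge1$. The points $y$, $\sigma(t-h)$ and $\sigma(t+h)$ satisfy the hypothesis of Corollary 4.2. Together with the Bishop–Gromov inequality, this gives
$$\begin{aligned}c\,h^2\,V(\sigma(t),1)\le V(\sigma(t),h)&\le V(\sigma(0),t+h)-V(\sigma(0),t-h)\\&\le\frac{2nh}{t+h}\,V(\sigma(0),t+h)\le Ch.\end{aligned}$$
By Lemma 6.1, in all cases
$$h\le\exp\big(o(\sqrt{\log R})\big).\tag{6.1}$$
Since $d(y,\sigma(R))\le2h+1$, part 1 follows.

The Abresch–Gromoll inequality [AG] and (6.1) give
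$$d(y,\sigma(0))+d(y,\sigma(2t))-2t\le C\,(h^n/t)^{1/(n-1)}\to0\qquad\text{as }y\to\infty.$$
So, for any $y_i\to\infty$, the segments from $y_i$ to $\sigma(0)$ and to $\sigma(2t_i)$ subconverge to two rays that together form a line. The splitting theorem for Ricci limit spaces [CC1] proves part 2. ∎

### Optimality of the rate

Let $\varepsilon(R)\to0$ be given. Fix a smooth function $\chi\ge0$ with integral $1$ and compact support in $(\frac12,1)$. Fix a small $c>0$. Choose $\tau_1\ge2$ and $\tau_{j+1}\ge2\tau_j$, growing so fast that $2^{-j}\sqrt{\tau_j}\to\infty$ and $\varepsilon(R)\le c\,4^{-j}$ for $R\ge e^{\tau_j}/2$. Define $\beta$ on $[1,\infty)$ by $\beta(1)=0$ and
$$r\beta'(r)=c\sum_j2^{-j}\tau_j^{-1/2}\,\chi\Big(\frac{\log r}{\tau_j}\Big).$$
Then $\beta=0$ on $[1,2]$. If $c$ is small enough, depending only on $\chi$, then
$$0\le\beta'\le\frac1{4r},\qquad|\beta''|\le\frac1{r^2},\qquad\int_1^\infty r\beta'^2\,dr\le\frac18,\qquad\beta(e^{\tau_j})\ge c\,2^{-j}\sqrt{\tau_j}.$$

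Define $\Theta$ by $\Theta(\infty)=1$ and
$$\Theta'(r)=2\int_r^\infty e^{2(\beta(s)-\beta(r))}\beta'(s)^2\,ds.$$
The exponential is at most $(s/r)^{1/2}$. Hence $0\le\Theta'\le1/(4r)$ and $\frac12\le\Theta\le1$. Also $\Theta''+2\beta'\Theta'=-2\beta'^2$.

For small $\kappa>0$, consider
$$g=dr^2+f_1^2\,g_{S^2}+f_2^2\,g_{S^2},\qquad f_1=\kappa\Theta e^{\beta},\qquad f_2=\kappa e^{-\beta}.$$
Its radial Ricci eigenvalue is
$$-2\Big(\frac{f_1''}{f_1}+\frac{f_2''}{f_2}\Big)=4\beta'^2\,(\Theta^{-1}-1)\ge0.$$
The other eigenvalues are
$$\frac1{f_a^2}-\frac{f_a'^2}{f_a^2}-\frac{f_a''}{f_a}-2\,\frac{f_1'f_2'}{f_1f_2},\qquad a=1,2.$$
The first term is at least $(\kappa r)^{-2}$. The remaining terms are $O(r^{-2})$, independently of $\kappa$. So these eigenvalues are positive for small $\kappa$.

On $[1,2]$, $f_2$ is constant and $f_1$ is affine with slope in $(0,1)$. Extend to the left, keeping $f_2$ constant and $f_1$ smooth and concave, with $f_1=r-r_0$ near its zero $r_0<1$. This gives a smooth complete metric with $\mathrm{Ric}\ge0$ on $\mathbb R^3\times S^2$. It has linear volume growth, because $f_1^2f_2^2\le\kappa^4$.

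Take $p=(0,\xi)\in\mathbb R^3\times S^2$, $r=e^{\tau_j}$ and $R=r-r_0$. Then $\partial B_R(p)$ contains $\{r\}\times S^2\times\{\xi\}$. We have $f_1(r)\le r$, and $f_1$ varies by a bounded factor on $[r/2,2r]$. So antipodal points of this $2$-sphere are at distance at least $c'e^{\beta(r)}$, with $c'>0$ independent of $j$. For large $j$, therefore,
$$\operatorname{diam}\partial B_R(p)\ge c'\exp\big(c\,2^{-j}\sqrt{\tau_j}\big)\ge\exp\big(\varepsilon(R)\sqrt{\log R}\big).$$
This completes the proof of Theorem D. ∎
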